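\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assume}{Assumption}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\pa}{\partial}\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}\newcommand{\La}{\Lambda}\newcommand{\la}{\lambda}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\rot}{\operatorname{rot}}\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Controllability of viscous flows in polyhedra and in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the no-slip Navier-Stokes equations are globally approximately controllable, in any time and from any open set, in every domain of $\R^2$ or $\R^3$, however rough and whether bounded or not. In polygons, polyhedra and $C^1$ domains, every flow can also be brought exactly to rest. Previous results require a smooth wall, even for the null controllability of the Stokes system.
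\end{abstract}

\section{Introduction}

We consider a viscous fluid in a connected open set $\Omega\subset\R^d$, $d\in\{2,3\}$:
\begin{equation}\label{ns}
\begin{aligned}
\pa_t u-\Delta u+u\cdot\na u+\na p&=f,\qquad \dv u=0,\qquad t>0,\ x\in\Omega,\\
u|_{\pa\Omega}=0,\qquad u|_{t=0}&=u_0 .
\end{aligned}
\end{equation}
The viscosity has been scaled to one. The force $f$ is a control, which has to vanish outside a given nonempty open set $\cO\subset\Omega$. J.-L. Lions \cite{Lio} asked whether such a localized action can drive any state close to any other one, or to rest, in a prescribed time.

For small data this follows from Carleman estimates, see \cite{FGIP}. Large data are treated by Coron's return method, in which a strong potential flow carries the fluid through $\cO$. It succeeded without boundary \cite{CF} and under slip conditions \cite{Cor,CMS}. Along a no-slip wall the potential flow creates a Prandtl layer, and for a long time a small additional force outside $\cO$ was needed \cite{CMSZ}. In December 2026, Lions' questions were answered for \emph{smooth bounded} domains by Huang, Liu and Zhuo \cite{HLZ} and in \cite{STG}. See \cite{HLZZ,FDL} for scalar and finite-dimensional controls. By extension of the domain, \cite{HLZ} also covers a rectangle controlled at its two ends, where no corner is left uncontrolled.

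These results do not apply to a cubic tank, a rough container, or the exterior of an obstacle. The regularity of the wall enters twice.
\begin{itemize}
\item The proofs in \cite{HLZ,STG} use oscillating flows and construct their boundary layers. No such expansion is available at a corner, let alone on a fractal wall.
\item The Carleman and spectral inequalities for the Stokes system \cite{FGIP,CL} rest on boundary regularity. The heat equation has been treated in a class of Lipschitz domains \cite{AEWZ}, but we know of no such result for the Stokes system, even in a square.
\end{itemize}

\emph{Our purpose is to overcome both obstacles.} We obtain approximate controllability with no assumption on $\Omega$, and null controllability in all Lipschitz polyhedra and all bounded $C^1$ domains. Some comments on the method may help the reader.
\begin{itemize}
\item The central linear estimate resembles in outline the scheme that G\'erard-Varet, Maekawa and Masmoudi \cite{GMM} designed for concave Prandtl layers. One replaces the no-slip condition by an artificial one, and neutralizes the stretching term by a weight built from the background flow. The true condition is then restored by a Stokes corrector and a Neumann series. Our background flow and our weight are different from theirs.
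\item The background flow is a multipole of high order. It is huge near the control region and negligible well before the wall, so that no boundary layer has to be described.
\item Several ideas are borrowed. Sending the fluid to the control region and back appears in \cite{CMSZ}, and harmonic approximation is used to move fluid in \cite{GH}. The impulse variable is that of \cite{Ose}. The successive enlargement of the space of forces is modelled on \cite{AS,Shi}. Section \ref{sec.null} follows the strategy of \cite{LR}, applied to the Stokes system in \cite{CL}.
\end{itemize}

\section{Statements of the results}

Let $\mathcal V$ be the space of smooth solenoidal fields with compact support in $\Omega$, and let $\cH^0$, $\cH^1$ be its closures in $L^2$, $H^1$. The Stokes operator $A$ is the self-adjoint operator of $\cH^0$ given by the form $\int\na u:\na v$ on $\cH^1$. We set $\cH^s=D((1+A)^{s/2})$, with dual $\cH^{-s}$. Fields are extended by zero, so that $\cH^{1/2}\subset H^{1/2}(\R^d)$ by interpolation. Thus elements of $H^{-1/2}(\R^d)$ act as elements of $\cH^{-1/2}$. We put
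\[
\cS[f](t)=\int_0^te^{-(t-t')A}f(t')\,dt',\qquad Z=C([0,\tau];\cH^{1/2})\cap L^4(0,\tau;\cH^1).
\]
A \emph{strong solution} of \eqref{ns} on $[0,\tau]$ is a field $u\in Z$ such that $u=e^{-tA}u_0+\cS[f-u\cdot\na u]$. The basic properties of these solutions are recalled in Appendix \ref{app.strong}. A \emph{control} is a force in $L^2((0,\tau)\times\Omega)$ that vanishes outside $\cO$.

\begin{theorem}[Approximate controllability in any domain]\label{thm.app}
Let $\Omega$ be any connected open set, let $T,\delta>0$ and $u_0,u_1\in\cH^{1/2}$. There is a control for which \eqref{ns} has a strong solution on $[0,T]$ with $\|u(T)-u_1\|_{\cH^{1/2}}<\delta$.
\end{theorem}

Exact controllability is obtained under the following condition.

\begin{assume}\label{ass}
$\Omega$ is a bounded Lipschitz domain with one of two properties.

\noindent{\bf (i) Polyhedral wall:} $\overline\Omega$ is a finite union of simplices.

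\noindent{\bf (ii) Wide interior cones:} there are $h>0$ and $\beta\in(0,\frac\pi2)$, with $\sin\beta>\frac{\sqrt e}2$, such that each $x\in\Omega$ is the vertex of a cone $\{x+y:\ |y|<h,\ y\cdot\mathbf e>|y|\cos\beta\}\subset\Omega$, $|\mathbf e|=1$.
\end{assume}

No angle is excluded in (i). Condition (ii) holds for $C^1$ domains, and whenever the wall is locally a graph with Lipschitz constant at most $\frac23$.

\begin{theorem}[Global null controllability]\label{thm.null}
Under Assumption \ref{ass}, for all $T>0$ and $u_0\in\cH^{1/2}$ there is a control for which \eqref{ns} has a strong solution on $[0,T]$ with $u(T)=0$.
\end{theorem}

\begin{remark}
(1) For $u_0\in\cH^0$, one first follows an unforced Leray-Hopf solution \cite{Soh} until it enters $\cH^1$, which it does at almost every time. Both theorems then hold for weak solutions, with $u_1\in\cH^0$ and the $L^2$ norm in the first one.

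(2) A Lipschitz polyhedron is also null controllable from any open piece of one face. Glue a small pyramid on that piece, place $\cO$ in it, and restrict the solution to $\Omega$.

(3) We do not estimate the cost of the nonlinear controls. We do not know whether Theorem \ref{thm.null} holds in every Lipschitz domain.
\end{remark}

The two theorems rest on the next two statements. In the first, a force confined to a ball modifies the velocity in the double ball almost instantly.

\begin{theorem}\label{thm.jump}
There is $R_*=R_*(d)$ with the following property. Let $B(x_0,R_*r)\subset\Omega$ and $u_0\in\cH^1\cap C^\infty(\Omega)$. Let $\zeta\in\mathcal V$ be supported in $B(x_0,2r)$, and let $\delta>0$. There are $\tau<\delta$ and $f\in L^2((0,\tau)\times B(x_0,r))$ for which \eqref{ns} has a strong solution with $\|u(\tau)-u_0-\zeta\|_{\cH^{1/2}}<\delta$.
\end{theorem}

Under Assumption \ref{ass}, we write $E_\la$ for the span of the eigenfunctions of $A$ with eigenvalue at most $\la^2$.

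\begin{theorem}\label{thm.spec}
Under Assumption \ref{ass}, there are $C>0$ and $\alpha\in(1,2)$ such that
\begin{equation}\label{spec}
\|u\|_{L^2(\Omega)}\le e^{C\la^\alpha}\|u\|_{L^2(\cO)},\qquad u\in E_\la,\quad\la\ge2 .
\end{equation}
\end{theorem}

\section{General strategy}

We denote by $\rot w$ the matrix $(\pa_kw_i-\pa_iw_k)_{i,k}$, and we shall use
\begin{align}
v\cdot\na w+w\cdot\na v&=(\rot w)v+(\rot v)w+\na(v\cdot w),\label{id}\\
L_vm:=v\cdot\na m+\textstyle\sum_km_k\na v_k&=(\rot m)v+\na(v\cdot m).\label{lie}
\end{align}
The rest of this section is an outline. In Theorem \ref{thm.jump}, translation and the Navier-Stokes scaling allow us to take $x_0=0$ and $r=1$.

\subsection{First step: a weighted estimate without wall}

Let $\theta$ be a harmonic multipole of order $n\gg1$ centered at $0$. The field $a(t)\na\theta$ solves \eqref{ns} away from the origin, whatever the amplitude $a$. We use it to draw fluid from $B_2$ into $B_1$, where the control modifies it, and then we reverse the motion.

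This flow $V$ has size $\La=9^n$, so the usual energy estimate allows perturbations to grow like $e^\La$. This is far too much. Outside $B_1$, however, \eqref{id} and \eqref{lie} show that the linearized equation is, up to a gradient, the local system $\pa_tm+L_Vm-\Delta m=G$. We pose it in $\R^d$, forgetting the wall. The function $\operatorname{arcsinh}\theta$ increases along the flow at a rate that dominates $|\na V|$. The corresponding weight absorbs the stretching, and the growth drops to $\La^C$.

\subsection{Second step: return to the no-slip condition}

We then solve the Stokes system in $\Omega$ with force $(\pa_t-\Delta)m$. The vorticity of the correction obeys the heat equation. Over a time $\eps=\La^{-K}$ it hardly reaches the support of $V$, so the error can be removed by iteration. As all losses are powers of $\La$, a large $K$ makes viscosity and nonlinearity negligible, and a large $R_*$ does the same for the far field.

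\subsection{The spectral inequality}

Theorem \ref{thm.spec} is also proved on the vorticity, for which no boundary condition is available. We show that it is not small at some point at distance $c/\la$ from the wall, and we carry this information to $\cO$. In a narrow corner, chains of balls are too costly. There we prove that the vorticity is holomorphic in the logarithm of the distance to the vertex, on a strip of \emph{arbitrary} width.

\section{Weighted estimate under artificial boundary condition}\label{sec.weight}

In Sections \ref{sec.weight} to \ref{sec.jump}, $K\ge3$ is an integer that will be fixed in terms of $d$, $n$ is a large integer, and
\[
\La=9^n,\qquad\eps=\La^{-K},\qquad R=9^{3K+1},\qquad R_*=(4R)^{3K+1},\qquad B_{R_*}\subset\Omega .
\]
The constants implied by $\lesssim$ may depend on anything but $n$. \emph{The exponents $C$ in $\La^C$ depend only on $d$}, and in particular not on $K$.

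For $1\le k<l\le d$ and $c\in\{\pm1,\pm i\}$, set
\[
z(x)=\frac{4(x_k+ix_l)}{|x|^2},\qquad\theta(x)=|x|^{2-d}\operatorname{Re}(c\,z^n).
\]
We list these functions as $\theta_1,\dots,\theta_J$, $J\le12$, and put $\theta_0=0$. They are Kelvin transforms of harmonic polynomials, hence harmonic in $\R^d\setminus\{0\}$ and homogeneous of degree $2-d-n$. For $|x|\ge\frac12$ we have $|\na^p\theta|\le C_pn^p|z|^{n-p}$ and $|z|\le4/|x|$. Therefore, for each fixed $p$,
\begin{equation}\label{theta}
|\na^p\theta_j|\lesssim\La\quad(|x|\ge\tfrac12),\qquad|\na^p\theta_j|\lesssim\eps^3\quad(|x|\ge\tfrac R2).
\end{equation}
Take a radial cutoff $\chi\in C_c^\infty(\{\frac12<|x|<R\};[0,1])$ equal to $1$ for $\frac34\le|x|\le\frac R2$, and $\sigma_0\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{3/4}$. Define
\[
V_j=n^{-2}\chi\na\theta_j,\qquad\Phi_j=\operatorname{arcsinh}(\chi\theta_j),\qquad\sigma=\La^3\sigma_0 .
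\]
Let $T_j(s)$ be the solution operator of $\pa_sm+L_{V_j}m+\sigma m=0$ in $\R^d$.

Fix $b\in C_c^\infty((0,1))$, equal to $1$ on $[\frac13,\frac23]$ and monotone on each side of this interval. We perform $J+1$ round trips during the time $\tau=(J+1)\eps$:
\begin{equation}\label{time}
a(t)=\eps^{-1}b'(t'),\qquad V(t,x)=a(t)V_j(x),\qquad\text{for }t=\eps(j+t'),\ \ 0\le t'\le1,\ \ 0\le j\le J.
\end{equation}
Time norms are taken on $(0,\tau)$, and $Y=L^2(0,\tau;H^{-1/2}(\R^d))$. This section is devoted to the following estimates.

\begin{proposition}\label{prop.weight}
{\rm(1)} For $0\le s\le1$ we have $\|T_j(s)\|_{H^3\to H^3}\lesssim\La^C$.

{\rm(2)} For $G\in Y$, the solution of
\begin{equation}\label{eq.m}
\pa_tm+L_Vm+|a|\sigma m-\Delta m=G\quad\text{in }\R^d,\qquad m(0)=0,
\end{equation}
satisfies $\|m\|_{L^\infty H^{1/2}}+\|m\|_{L^2H^{3/2}}+\eps^{-1/4}\|m\|_{L^\infty L^2}\lesssim\La^C\|G\|_Y$.
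\end{proposition}

We begin with the pointwise inequality behind the choice of the weight.

\begin{lemma}\label{lem.point}
There is $C_0=C_0(d)$ such that, for $n$ large, $|\na V_j|\le C_0(1+V_j\cdot\na\Phi_j)$ on $\{|x|\ge\frac34\}$.
\end{lemma}

\begin{proof}
For $|x|\ge\frac R2$ this follows from \eqref{theta}. Where $\chi=1$, the claim reads
\[
|\na^2\theta|\le C_0\Big(n^2+\frac{|\na\theta|^2}{\sqrt{1+\theta^2}}\Big).
\]
It is clear if $|z|\le1$. If $|z|>1$, then $\frac34\le|x|<4$. Write $\theta=|x|^{2-d}|z|^n\cos(n\varphi+\varphi_c)$, where $\varphi$ is the polar angle in the $(x_k,x_l)$ plane. The radial derivative equals $-(n+d-2)\theta/|x|$. The derivative along the unit azimuthal vector has modulus at least $n|x|^{1-d}|z|^n|\sin(n\varphi+\varphi_c)|$. These two directions are orthogonal, so $|\na\theta|\ge n|z|^n/16$. We conclude since $\sqrt{1+\theta^2}\le3|z|^n$ and $|\na^2\theta|\le C_2n^2|z|^n$.
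\end{proof}

\begin{lemma}\label{lem.energy}
Let $\nu\in\{0,1\}$, and let $I=[t_0,t_1]$ satisfy $\nu|I|\le\La^{-2}$. Let $\mathsf a\in C(I)$ have constant sign, with $\int_I|\mathsf a|\le1$. Let $\mathsf M(x)$ be a matrix with $|\mathsf M|\le k|\na V_j|$. If
\[
\pa_ty+\mathsf a\,(V_j\cdot\na y+\mathsf My)+|\mathsf a|\sigma y-\nu\Delta y=G_1+\nu G_2\quad\text{in }I\times\R^d,
\]
then, with an exponent $C_k$ depending only on $d$ and $k$,
\[
\|y\|_{L^\infty L^2}+\nu\|\na y\|_{L^2L^2}\lesssim\La^{C_k}\big(\|y(t_0)\|_{L^2}+\|G_1\|_{L^1L^2}+\nu\|G_2\|_{L^2H^{-1}}\big).
\]
\end{lemma}

\begin{proof}
Let $\mu=(k+d)C_0$ and $\xi=\exp(-\operatorname{sgn}(\mathsf a)\mu\Phi_j)$. By \eqref{theta}, $\xi^{\pm1}\lesssim\La^\mu$ and $|\na\Phi_j|\lesssim\La$. We test the equation against $\xi^2y$. With $L^2$ norms, this gives
\begin{multline*}
\frac12\frac d{dt}\|\xi y\|^2+\nu\|\xi\na y\|^2+|\mathsf a|\int\big(\mu V_j\cdot\na\Phi_j-(k+d)|\na V_j|+\sigma\big)|\xi y|^2\\
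\le2\nu\mu\|\na\Phi_j\|_{L^\infty}\|\xi y\|\,\|\xi\na y\|+\langle G_1+\nu G_2,\xi^2y\rangle .
\end{multline*}
The bracket is at least $-\mu$. Outside $B_{3/4}$ this is Lemma \ref{lem.point}. Inside, $\sigma=\La^3$ while the other terms are $\lesssim\La^2$. Moreover,
\[
|\langle G_2,\xi^2y\rangle|\lesssim\La^\mu\|G_2\|_{H^{-1}}(\|\xi\na y\|+\La\|\xi y\|).
\]
We absorb $\|\xi\na y\|$ and apply Gronwall's lemma. Its exponent is $\lesssim\int_I|\mathsf a|+\nu\La^2|I|\le2$. Removing the weight costs a further power of $\La$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.weight}]
(1) For $p\le3$, $y=\na^pm$ solves a system as in Lemma \ref{lem.energy}, with $\nu=0$, $\mathsf a=1$ and $k=k(d)$. Its source $G_1$ involves only lower derivatives of $m$, with coefficients $\lesssim\La^3$. Induction on $p$ gives the bound.

(2) We apply the lemma with $\nu=1$ on the $2(J+1)\le26$ successive intervals of length $\eps/2$. Treating $G$ first as $G_2$ and then as $G_1$, we find
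\[
\|m\|_{L^\infty L^2\cap L^2H^1}\lesssim\La^C\|G\|_{L^2H^{-1}},\qquad\|m\|_{L^\infty L^2}\lesssim\La^C\eps^{1/2}\|G\|_{L^2L^2}.
\]
We then apply it to $\na m$, with $G_2=\na G$ and $|G_1|\lesssim|a|\La^3|m|$. This yields $\|m\|_{L^\infty H^1\cap L^2H^2}\lesssim\La^C\|G\|_{L^2L^2}$. The claim follows by interpolation.
\end{proof}

\section{Construction of the no-slip corrector}

\begin{proposition}\label{prop.lin}
Let $K$ be large enough, depending on $d$. There is a linear map $\mathcal W:Y\to Z$, of norm $\lesssim\La^C$, such that $w=\mathcal WG$ satisfies
\begin{equation}\label{eq.lin}
w=\cS[G-(\rot w)V+f]\qquad\text{for some }f\in L^2((0,\tau)\times B_1).
\end{equation}
\end{proposition}

The small factor in the iteration comes from the next observation.

\begin{lemma}\label{lem.heat}
Let $v\in C([0,\tau];L^2(B_{2R}))$ satisfy $v(0)=0$ and $(\pa_t-\Delta)\rot v=0$. Then $|\rot v|\lesssim\eps^2\|v\|_{L^\infty L^2(B_{2R})}$ on $(0,\tau)\times B_R$.
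\end{lemma}

\begin{proof}
Extended by zero to $t<0$, $\rot v$ still solves the heat equation. Interior estimates bound $\pa_t^2\rot v$ on $(-1,\tau)\times B_R$ by a multiple of $\|v\|_{L^\infty L^2(B_{2R})}$. Integrate twice from $t=0$.
\end{proof}

From now on $\eta\in C_c^\infty(B_{2R})$ equals $1$ near $\overline B_R$, and $E$ is the fundamental solution of $\Delta$.

\begin{proof}[Proof of Proposition \ref{prop.lin}]
Given $G$, let $m$ solve \eqref{eq.m}, and set
\[
F=-L_Vm-|a|\sigma m,\qquad w=\cS[G+F].
\]
Thus $(\pa_t-\Delta)m=G+F$, and $F$ is supported in $\overline B_R$.

\emph{Bound on $w$.} Define $Qv=\dv(\eta\,E*\rot(\eta v))$, where the divergence acts on the second index. This operator is bounded on every $H^s(\R^d)$. Its values are solenoidal and supported in a fixed compact subset of $\Omega$. So it maps $H^s$ to $\cH^s$ for $s=0,1$, and for $s=\frac12$ by interpolation. As $\eta=1$ near the support of $F$,
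\[
QF=F-\na(\eta\,E*\dv F)+F',\qquad F'=(E*\dv F)\na\eta+(E*\rot F)\na\eta .
\]
The supports of $F$ and $\na\eta$ are disjoint. By Proposition \ref{prop.weight},
\[
\|F'\|_{L^2L^2}\lesssim\|F\|_{L^2H^{-1}}\lesssim\eps^{-1/2}\La^3\|m\|_{L^\infty L^2}\lesssim\eps^{-1/4}\La^C\|G\|_Y .
\]
Uniqueness for the Stokes system in the energy class gives $Qm=\cS[(\pa_t-\Delta)Qm]$. Since $\cS$ annihilates gradients of compactly supported $H^1$ functions, we obtain
\[
w=Qm+\cS\big[G-QG+\Delta Qm-Q\Delta m\big]-\cS[F'].
\]
We bound the first two terms by Proposition \ref{prop.weight}, the embedding $L^\infty H^{1/2}\cap L^2H^{3/2}\subset L^4H^1$, and \eqref{stokes}. For the third, the last inequality in \eqref{stokes} gains $\eps^{1/4}$. Hence $\|w\|_Z\lesssim\La^C\|G\|_Y$.

\emph{Iteration.} By \eqref{lie}, $w$ solves \eqref{eq.lin} with $f=-|a|\sigma m$ and with $G$ replaced by $G+\mathcal TG$, where
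\[
\mathcal TG=(\rot(w-m))V .
\]
The fields $w$ and $m$ are driven by the same force, so $\rot(w-m)$ solves the heat equation in $\Omega$. Lemma \ref{lem.heat} and the bound $|V|\lesssim\La/\eps$ give $\|\mathcal T\|_{Y\to Y}\lesssim\La^C\eps$. This is less than $\frac12$ if $K>C$ and $n$ is large. We define $\mathcal WG$ as the field $w$ built from $(I+\mathcal T)^{-1}G$.
\end{proof}

\section{Nonlinear construction: Proof of Theorem \ref{thm.jump}}\label{sec.jump}

\subsection{The approximate solution}

\begin{lemma}\label{lem.flush}
For $n$ large, $\zeta=\sum_{j=0}^J\zeta_j$, where $\zeta_j\in C_c^\infty(B_2)^d$, $\|\zeta_j\|_{H^3}\lesssim\La^3$, and $T_j(1)\zeta_j$ is supported in $\overline B_{3/4}$.
\end{lemma}

\begin{proof}
Let $\frac12\le|x|\le2$. Some pair $k<l$ satisfies $x_k^2+x_l^2\ge\frac23|x|^2$, and then $|z|\ge\frac32$. Hence $\max_j\theta_j(x)\ge\frac13(\frac32)^n\ge2n^2$. Take a smooth $\psi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
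\[
\zeta_0=(1-\chi)\zeta,\qquad\zeta_j=\frac{\psi(\theta_j/n^2)}{\sum_{i=1}^J\psi(\theta_i/n^2)}\,\chi\zeta\quad(j\ge1).
\]
The bound follows from \eqref{theta}. The support of $T_j(s)\zeta_j$ is carried by the flow of $V_j$, which settles the case $j=0$. For $j\ge1$, a trajectory issued from this support starts with $\theta_j\ge n^2$, and $\theta_j$ is nondecreasing along it. By homogeneity,
\[
\frac{d|x|}{ds}=-\chi\,\frac{(n+d-2)\theta_j}{n^2|x|}\le-\frac n2\chi .
\]
So the trajectory enters $\overline B_{3/4}$ before $s=1$ and remains there.
\end{proof}

Let $\gamma$ be smooth, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. With $t=\eps(j+t')$ as in \eqref{time}, define
\[
\bar m(t)=T_j(b(t'))\big(\eta u_0+\zeta_0+\dots+\zeta_{j-1}+\gamma(t')\zeta_j\big).
\]
This field is smooth. Since $b=1$ on the support of $\gamma'$,
\begin{equation}\label{eq.mbar}
\pa_t\bar m+L_V\bar m=-a\sigma\bar m+\eps^{-1}\gamma'(t')\,T_j(1)\zeta_j ,
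\end{equation}
and the right-hand side is supported in $B_1$. The field $g=\bar m-\eta u_0$ is supported in $\overline B_R$, with $g(0)=0$ and $g(\tau)=\zeta$. By Proposition \ref{prop.weight}, $\|g\|_{H^3}+\eps\|\pa_tg\|_{H^2}\lesssim\La^C$.

To make $g$ solenoidal, we apply Lemma \ref{lem.div} to $\dv g(t)$ and set $\tilde g=g-\na\pi-k^{in}-k^{out}$. Then $\tilde g(t)\in\mathcal V$. The correction is linear in $\dv g$, so $\tilde g(0)=0$, $\tilde g(\tau)=\zeta$, and
\begin{equation}\label{gt}
\|\tilde g\|_{H^2}\lesssim\La^C,\qquad\|k^{out}\|_{H^1}+\eps\|\pa_tk^{out}\|_{L^2}\lesssim\La^C\eps^3 .
\end{equation}

We also need solenoidal versions of the $V_j$. Write $X\simeq X'$ if $X-X'$ is the sum of a field in $C_c^\infty(B_1)$ and of a field in $C_c^\infty(B_{R_*})$ whose $C^2$ norm is $\lesssim\eps^3$. The function $\Delta(\chi\theta_j)$ splits into a part supported in $\overline B_{3/4}$ and a part supported in $\{\frac R2\le|x|\le R\}$. Both have zero mean, because $\chi$ is radial and $\theta_j$ has zero spherical means. We correct them by the Bogovskii operators of $B_1$ and $B_{R_*}$ (Appendix \ref{app.div}). By \eqref{theta}, this produces $W_j\in\mathcal V$ with
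\begin{equation}\label{W}
W_j\simeq n^{-2}\na(\chi\theta_j)\simeq V_j,\qquad|W_j|\lesssim\La .
\end{equation}
We set $U=a(t)W_j$ during the $j$-th round trip, so that $U(0)=U(\tau)=0$.

Finally let $y=e^{-tA}u_0$, which is bounded in $\cH^1$. The matrix $\rot y$ solves the heat equation in $\Omega$, with data that are smooth in $\Omega$. It is therefore smooth on $[0,1]\times\overline B_R$, and
\begin{equation}\label{roty}
|\rot(y-u_0)|\lesssim\eps\qquad\text{on }(0,\tau)\times B_R .
\end{equation}

\subsection{The remainder}

We look for $u=U+v$, with $v=y+\tilde g+w$ and $w\in Z$. The field $U+\tilde g$ is smooth, takes values in $\mathcal V$ and vanishes at $t=0$. So $u$ is a strong solution with force $f$ if and only if
\[
w=\cS\big[f-(\pa_t-\Delta)(U+\tilde g)-u\cdot\na u\big].
\]
Let $\equiv$ denote equality modulo gradients of compactly supported $L^2H^1$ functions and elements of $L^2((0,\tau)\times B_1)$. The former are annihilated by $\cS$, and the latter can be put into $f$. By \eqref{id} and \eqref{W},
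\begin{align*}
(\pa_t-\Delta)U+U\cdot\na U&\equiv G_1,&\|G_1\|_{L^\infty L^2}&\lesssim\La\eps,\\
U\cdot\na v+v\cdot\na U&\equiv(\rot v)V+\mathcal Nv,&\|\mathcal Nv(t)\|_{L^2}&\lesssim\eps^2\|v(t)\|_{H^1},
\end{align*}
where $\mathcal N$ is linear and collects the outer parts in \eqref{W}. By \eqref{eq.mbar} and \eqref{lie}, we have $\pa_t\bar m+(\rot\bar m)V\equiv0$. As $\eta=1$ near the support of $V$, it follows that
\[
(\pa_t-\Delta)\tilde g+(\rot(y+\tilde g))V\equiv G_2:=-\Delta\tilde g+(\rot(y-u_0))V-\pa_tk^{out}-(\rot k^{out})V .
\]
Estimates \eqref{gt} and \eqref{roty} give $\|G_2\|_{L^\infty L^2}\lesssim\La^C$. In view of Proposition \ref{prop.lin}, it is enough to solve
\[
w=-\mathcal W\big[G_1+G_2+\mathcal Nv+v\cdot\na v\big],\qquad v=y+\tilde g+w .
\]
We have $\|G_1+G_2\|_Y\lesssim\La^C\eps^{1/2}$ and $\|y+\tilde g\|_{L^4H^1}\lesssim\La^C\eps^{1/4}$. Consider the ball $\|w\|_Z\le\eps^{1/4}$. There, by \eqref{bil}, the right-hand side has norm $\lesssim\La^C\eps^{1/2}$ and Lipschitz constant $\lesssim\La^C\eps^{1/4}$.

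We now fix $K$, large enough for Proposition \ref{prop.lin} and larger than $4C$ for these last exponents. This determines $R_*$ in terms of $d$. For $n$ large the map is a contraction of the ball, and its fixed point satisfies
\[
u(\tau)=e^{-\tau A}u_0+\zeta+w(\tau)\longrightarrow u_0+\zeta\quad\text{in }\cH^{1/2},\qquad n\to\infty .
\]
Since $\tau\to0$, Theorem \ref{thm.jump} is proved.\qed

\section{Approximate controllability: Proof of Theorem \ref{thm.app}}

For $u_0\in\cH^{1/2}$, let $\cA(u_0)$ be the closure in $[0,\infty)\times\cH^{1/2}$ of the set of pairs $(\tau,u(\tau))$, where $u$ is a strong solution issued from $u_0$ and driven by a control. Continuity with respect to the data (Lemma \ref{lem.stab}) gives
\begin{equation}\label{trans}
(\tau_1,u_1)\in\cA(u_0),\ \ (\tau_2,u_2)\in\cA(u_1)\quad\Longrightarrow\quad(\tau_1+\tau_2,u_2)\in\cA(u_0).
\end{equation}
Call a force $f\in L^2(0,\tau;\cH^{-1/2})$ \emph{admissible} if $(\tau,u(\tau))\in\cA(u(0))$ for every strong solution $u$ driven by $f$. Controls are admissible, and by \eqref{trans} so are concatenations of admissible forces. By Lemma \ref{lem.stab}, $f$ is admissible as soon as $\cS[f_k]\to\cS[f]$ in $Z$ for some admissible forces $f_k$.

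Let $\cE$ be the set of $h\in\cH^0$ such that the constant force $ch$ is admissible for every $c\in\R$ and every $\tau$.

\begin{lemma}\label{lem.E}
$\cE$ is a closed subspace of $\cH^0$, and every force in $L^2(0,\tau;\cE)$ is admissible. If $\zeta\in\mathcal V$ and $(0,u+c\zeta)\in\cA(u)$ for all $u\in\cH^{1/2}$ and $c\in\R$, then $\zeta\in\cE$.
\end{lemma}

\begin{proof}
Closedness follows from \eqref{stokes}. For $h_1,h_2\in\cE$, let $f_k$ alternate between $2h_1$ and $2h_2$ on intervals of length $\tau/k$. Then $f_k-h_1-h_2=\epsilon_k(t)(h_1-h_2)$, where $|\epsilon_k|=1$ and the primitive of $\epsilon_k$ is $O(1/k)$. We have $\cS[\epsilon_kh]\to0$ in $Z$: integrate by parts in time if $h\in D(A^2)$, and argue by density otherwise. So $h_1+h_2\in\cE$. Step functions are dense in $L^2(0,\tau;\cE)$, whence the second claim.

For the last one, let $u$ be a strong solution with force $c\zeta$. Put $t_i=i\tau/k$ for $1\le i\le k$, and
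\[
y_k(t)=e^{-tA}u(0)+\frac{c\tau}k\sum_{t_i\le t}e^{-(t-t_i)A}\zeta .
\]
These Riemann sums satisfy $y_k-e^{-tA}u(0)\to\cS[c\zeta]$ in $\cH^1$, uniformly on $[0,\tau]$. By Lemma \ref{lem.stab}, the equation $u_k+\cS[u_k\cdot\na u_k]=y_k$ is solvable for large $k$, and $u_k(\tau)\to u(\tau)$ in $\cH^{1/2}$. Now $u_k$ is an unforced strong solution between the $t_i$, and it jumps by $c\tau\zeta/k$ at each of them. Hence $(\tau,u_k(\tau))\in\cA(u(0))$ by \eqref{trans}, and we pass to the limit.
\end{proof}

\begin{lemma}
$\cE=\cH^0$.
\end{lemma}

\begin{proof}
Let $D$ be the largest open set on which all $v\in\cE^\perp$ vanish. A ball $B$ lies in $D$ exactly when $\cE$ contains the projection on $\cH^0$ of every field in $L^2(B)$. In particular $\cO\subset D$. We claim that
\begin{equation}\label{double}
B(x_0,r)\subset D,\ \ B(x_0,R_*r)\subset\Omega\quad\Longrightarrow\quad B(x_0,2r)\subset D .
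\end{equation}
Let $\zeta\in\mathcal V$ be supported in $B(x_0,2r)$. The forces given by Theorem \ref{thm.jump} are admissible by Lemma \ref{lem.E}. So $(0,u+\zeta)\in\cA(u)$ for $u\in\cH^1\cap C^\infty(\Omega)$. This extends to all $u\in\cH^{1/2}$, because the unforced solution belongs to $\cH^1\cap C^\infty(\Omega)$ at almost every small time (Appendix \ref{app.strong}). Thus $\zeta\in\cE$. Consequently, any $v\in\cE^\perp$ satisfies $\rot v=0$ in $B(x_0,2r)$. Being solenoidal, it is harmonic there. As it vanishes on $B(x_0,r)$, \eqref{double} follows.

Starting from a small radius and iterating \eqref{double}, we see that every $x_0\in D$ is the center of a ball in $D$ of radius $\min(1,\operatorname{dist}(x_0,\pa\Omega)/R_*)$. So $D$ is closed in $\Omega$, and $D=\Omega$.
\end{proof}

By density, every force in $L^2\cH^{-1/2}$ is now admissible. For any $T'>0$, the field
\[
(1-t/T')\,e^{-tA}u_0+(t/T')\,e^{-(T'-t)A}u_1
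\]
is a strong solution with such a force. Hence $(T',u_1)\in\cA(u_0)$.

It remains to adjust the final time. By Lemma \ref{lem.stab}, there are $t_*\in(0,T)$ and a neighborhood of $u_1$ from which unforced solutions stay $\delta$-close to $u_1$ on $[0,t_*]$. Taking $T'=T-t_*/2$, we reach this neighborhood at some time in $(T-t_*,T)$, and we then switch off the control.\qed

\section{Null controllability: Proof of Theorems \ref{thm.spec} and \ref{thm.null}}\label{sec.null}

In this section, $c$ and $C$ are independent of $\la$ and $u$, and $\|\cdot\|$ is the $L^2(\Omega)$ norm. We set $\rho(x)=\operatorname{dist}(x,\pa\Omega)$. Let $u\in E_\la$ with $\|\na u\|=1$, and define
\[
\omega=\rot u,\qquad\Xi(s,\cdot)=\rot\big(\cosh(s\sqrt A)u\big).
\]
On $E_\la$ we have $\rot Av=-\Delta\rot v$ and $\|\rot v\|^2=2\|\na v\|^2$. Hence $\Xi$ is harmonic in $\R\times\Omega$, even in $s$, and $\|\Xi(s)\|\le\sqrt2e^{\la|s|}$.

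We use the interior stability estimate for the Cauchy problem \cite{LR,ARRV}. For a compact set $\mathcal K\subset(-1,1)\times\Omega$ and a ball $B\Subset\cO$, there is $\vartheta\in(0,1)$ such that every harmonic $\Xi$ with $\pa_s\Xi(0)=0$ satisfies
\[
\sup_{\mathcal K}|\Xi|\le C\|\Xi(0)\|_{H^1(B)}^\vartheta\|\Xi\|_{L^2((-1,1)\times\Omega)}^{1-\vartheta}.
\]
By local interpolation between $H^{-1}$ and $H^3$, $\|\omega\|_{H^1(B)}\le Ce^{\la/2}\|u\|_{L^2(\cO)}^{1/2}$. In view of Poincar\'e's inequality, Theorem \ref{thm.spec} reduces to finding a fixed compact set $\mathcal K$ and $\alpha\in(1,2)$ with
\begin{equation}\label{goal}
\sup_{\mathcal K}|\Xi|\ge e^{-C\la^\alpha}.
\end{equation}

\begin{lemma}\label{lem.start}
There is $x\in\Omega$ with $\rho(x)\ge c/\la$ and $|\omega(x)|\ge c$.
\end{lemma}

\begin{proof}
Glue the inward directions of the Lipschitz charts by a partition of unity. This gives a smooth field $X$ such that $\Psi_t=\mathrm{id}+tX$ maps $\overline\Omega$ into $\Omega\cap\{\rho\ge ct\}$ for small $t>0$. The Piola transform $u_t=\big((\det\na\Psi_t)^{-1}(\na\Psi_t)u\big)\circ\Psi_t^{-1}$ is solenoidal and supported in this set. It satisfies $\|\na u_t\|\le C$ and $\|u_t-u\|\le Ct$. Since $\|Au\|\le\la$,
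\[
1=\langle Au,u-u_t\rangle+\tfrac12\langle\omega,\rot u_t\rangle\le Ct\la+C\|\omega\|_{L^2(\{\rho\ge ct\})}.
\]
Take $t$ equal to a small multiple of $1/\la$.
\end{proof}

\subsection{Domains with wide cones}

Assume (ii), and put $\kappa=\sin\beta$. Let $x$ be given by Lemma \ref{lem.start} and let $\mathbf e$ be the axis of its cone. For $r\le r_0=\min(h,1)/4$, denote by $\mathcal B(r,\varrho)$ the ball of $\R^{1+d}$ with center $(0,x+r\mathbf e)$ and radius $\varrho r$. Then $\mathcal B(r,\kappa)\subset\R\times\Omega$, and $\|\Xi\|_{L^2(\mathcal B(r,\kappa))}\le e^{\la r}$. Set
\[
\ell(r)=\la r-\log\|\Xi\|_{L^2(\mathcal B(r,1/2))}\ge0 .
\]
For $q<1$ close to $1$ we have $\mathcal B(qr,\frac12)\subset\mathcal B(r,1-\frac q2)$. The logarithm of the $L^2$ norm of a harmonic function on concentric balls is convex in the logarithm of the radius. Therefore
\[
\vartheta\,\ell(r)\le\ell(qr)+\la r,\qquad\vartheta=\frac{\log\big(\kappa/(1-q/2)\big)}{\log(2\kappa)} .
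\]
Write $\vartheta=q^{\alpha_0}$. As $q\to1$, $\alpha_0$ tends to $1/\log(2\kappa)$, which lies in $(1,2)$ because $\sqrt e<2\kappa<2$. We fix $q$ so that $1<\alpha_0<2$.

Let $r_i=q^ir_0$, and let $k$ be the first index with $r_k\le c/(4\la)$, where $c$ is as in Lemma \ref{lem.start}. The ball $\mathcal B(r_k,3)$ lies in $\R\times\Omega$, and the norm of $\Xi$ on it is at most $C$. By the mean value property at $(0,x)$, the norm on $\mathcal B(r_k,2)$ is at least $c\la^{-C}$. Convexity then gives $\ell(r_k)\le C\log\la$. Iterating,
\[
\ell(r_0)\le q^{-k\alpha_0}\ell(r_k)+\la r_0\sum_{i<k}q^{i-(i+1)\alpha_0}\le C\la^{\alpha_0}\log\la .
\]
Since $\kappa>\frac12$, $\mathcal B(r_0,\frac12)$ lies in a fixed compact set. This proves \eqref{goal} for any $\alpha\in(\alpha_0,2)$.

\subsection{Polyhedra}

The next lemma adapts the analyticity proof of Morrey and Nirenberg \cite{MN} to the dilation field, which is tangent to a conical wall. We set $\mathcal D=x\cdot\na+d-1$.

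\begin{lemma}\label{lem.dil}
Suppose that $0\in\pa\Omega$ and that $\Omega$ coincides in $B_{r_0}$, $r_0\le1$, with a cone of vertex $0$. There is $C_1=C_1(d)$ such that, for all $L\ge1$ and $k\ge0$,
\[
\|\na\mathcal D^ku\|_{L^2(\Omega\cap B_{r_0e^{-L}})}\le CM^{k+1},\qquad M=C_1\Big(\frac{k+1}L+e^L\la\Big).
\]
\end{lemma}

\begin{proof}
Let $\ell=L/(k+1)$, $r_j=r_0e^{-j\ell}$, $\mathsf h=1+1/\ell$ and $u_j=\mathcal D^ju$.

We first check that $u_j$ coincides in $B_{r_1}$ with an element of $\cH^1$. Take a field $\chi_0(|x|)x$ supported in $B_{r_0}$ and equal to $x$ near $\overline B_{r_1}$. Its flow preserves $\Omega$. Let $\mathcal P_t$ be the group of Piola pull-backs. Its generator is bounded from $\cH^1$ to $\cH^0$, and equals $\mathcal D$ in $B_{r_1}$. The field $\mathcal P_tu$ solves a coercive variational problem on $\cH^1$, whose coefficients are smooth in $t$ and whose source is $\mathcal P_tAu$. So if $t\mapsto\mathcal P_tAu$ is $C^p$ in $\cH^1$, hence $C^{p+1}$ in $\cH^0$, then $t\mapsto\mathcal P_tu$ is $C^{p+1}$ in $\cH^1$. As $AE_\la\subset E_\la$, these maps are $C^\infty$, and the claim follows.

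For $0\le j\le k$, let $N_j$ be the supremum of
\[
\|\na u_j\|_{L^2(\Omega\cap B_{r_{j+1}})}+\big\||x|^{-1}u_j\big\|_{L^2(\Omega\cap B_{r_{j+1}})}
\]
over all $u\in E_\la$ with $\|\na u\|\le1$. Hardy's inequality gives $N_0\le C_H$, with $C_H$ depending only on $\Omega$. Put $N_{-1}=C_H$. The definition of $\mathcal D$ shows that
\begin{equation}\label{low}
\big\||x|^{-1}u_{j+1}\big\|_{L^2(\Omega\cap B_{r_{j+1}})}\le2N_j,\qquad j\ge-1 .
\end{equation}
We prove by induction that $N_j\le C_HM^{j+1}$. Since $\Delta\mathcal D=(\mathcal D+2)\Delta$,
\begin{equation}\label{eq.uj}
-\Delta u_{j+1}+\na p_{j+1}=(\mathcal D+2)^{j+1}Au\qquad\text{in }\Omega\cap B_{r_0}.
\end{equation}
Let $\psi\in C_c^\infty(B_{r_{j+1}};[0,1])$ equal $1$ on $B_{r_{j+2}}$, with $|x|^i|\na^i\psi|\le C\mathsf h^i$ for $i=1,2$. We test \eqref{eq.uj} against
\[
\phi=\dv\big(\psi^4(u_j\otimes x-x\otimes u_j)\big)=\psi^4u_{j+1}+(x\cdot\na\psi^4)u_j-(u_j\cdot\na\psi^4)x .
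\]
This field is solenoidal and lies in $H^1_0$. It can be pushed inward as in Lemma \ref{lem.start} and mollified, so the pressure drops out. Moreover,
\[
|\na\phi-\psi^4\na u_{j+1}|\le C\psi^2\big(\mathsf h|x|^{-1}|u_{j+1}|+\mathsf h|\na u_j|+\mathsf h^2|x|^{-1}|u_j|\big).
\]
We apply \eqref{low} and the induction hypothesis to $\la^{-2}Au$. As $M\ge k/L$, the right-hand side of \eqref{eq.uj} has $L^2(\Omega\cap B_{r_{j+1}})$ norm at most
\[
2C_H\la^2(M+2)^{j+1}\le2C_H\la^2e^{2L}M^{j+1}.
\]
With constants depending only on $d$, we obtain
\[
\|\psi^2\na u_{j+1}\|^2\le C(\mathsf hN_j+\mathsf h^2N_{j-1})^2+CC_H\la^2e^{2L}M^{j+1}(N_j+\mathsf hN_{j-1}).
\]
Since $\mathsf h\le M$, this and \eqref{low} give $N_{j+1}\le C(\mathsf h+e^L\la)C_HM^{j+1}$. The induction closes for $C_1$ large. Finally $r_{k+1}=r_0e^{-L}$.
\end{proof}

In the setting of Lemma \ref{lem.dil}, let $y\in\Omega$ with $|y|=r_0e^{-L-1}$, and suppose that $\rho(e^ty)\ge c/\la$ for $t\in[-t_*,0]$. The function
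\[
\Theta(t)=e^{dt}\omega(e^ty)\qquad\text{has derivatives}\qquad\Theta^{(k)}(t)=e^{dt}(\rot u_k)(e^ty).
\]
By \eqref{eq.uj}, $-\Delta\rot u_k=\rot(\mathcal D+2)^kAu$. Apply Lemma \ref{lem.dil} to $u$ and to $Au$, and use the interior $L^\infty$ estimate for the Laplacian on the ball of center $e^ty$ and radius $\rho(e^ty)$. This gives $|\Theta^{(k)}|\le C_L\la^CM^{k+1}$ on $[-t_*,0]$.

Summing the Taylor series, we see that $\Theta$ is holomorphic within distance $c_1L$ of $[-t_*,0]$, where $c_1=c_1(d)$, and bounded there by $e^{C_L\la}$. Let $t_*\ge1$. By Harnack's inequality, the harmonic measure of $[-1,0]$ in this region, seen from $-t_*$, is at least $c_Le^{-C_2t_*/L}$ with $C_2=C_2(d)$. The two-constants theorem yields
\begin{equation}\label{two}
C_L\la-\log\sup_{[-1,0]}|\Theta|\le c_L^{-1}e^{C_2t_*/L}\big(C_L\la-\log|\Theta(-t_*)|\big).
\end{equation}

Now assume (i). Fix $\delta<1/d$ and take $L=\max(1,C_2/\delta)$. Triangulate $\pa\Omega$. Let $\rho_i$ be the distance to the $i$-skeleton, so that $\rho_{d-1}=\rho$, and put $\rho_{-1}=1$. For $x_0$ in the $i$-skeleton, the simplices that do not contain $x_0$ are at distance at least $c\rho_{i-1}(x_0)$ from it. So $\Omega$ coincides with a cone of vertex $x_0$ in $B(x_0,r_0)$, where $r_0=c_2\rho_{i-1}(x_0)\le1$ and $c_2$ depends only on the triangulation.

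We show, by downward induction on $i$ from $d-1$ to $-1$, that there is $x\in\Omega$ with
\begin{equation}\label{ind}
\rho(x)\ge c\max(\rho_i(x),1/\la),\qquad|\omega(x)|\ge\exp\big(-C\la^{1+(d-1-i)\delta}\big).
\end{equation}
For $i=d-1$ this is Lemma \ref{lem.start}. Let $x$ satisfy \eqref{ind} with $i\ge0$. Choose the origin $x_0$ at a nearest point of the $i$-skeleton, so that $|x|=\rho_i(x)$.

If $|x|\ge r_0e^{-L-2}$, then $\rho_{i-1}(x)\le C|x|$, and $x$ itself satisfies \eqref{ind} at rank $i-1$. Otherwise $x=e^{-t_*}y$, with $|y|=r_0e^{-L-1}$ and $1\le t_*\le\log\la+C$. Along the segment $[x,y]$, the ratio $\rho(\cdot)/|\cdot|$ is constant and at least $c$. So \eqref{two} applies, with $e^{C_2t_*/L}\le C\la^\delta$. It provides a point $x'=e^ty$, $t\in[-1,0]$, where $|\omega(x')|\ge\exp(-C\la^{1+(d-i)\delta})$. Since $\rho(x')\ge cr_0\ge c'\rho_{i-1}(x')$ and $\rho(x')\ge\rho(x)$, the induction is complete.

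At rank $-1$, \eqref{ind} is \eqref{goal} with $\alpha=1+d\delta$. Theorem \ref{thm.spec} follows.\qed

\subsection{Proof of Theorem \ref{thm.null}}

We use Miller's form \cite{Mil} of the Lebeau-Robbiano method. For a nonnegative self-adjoint operator and a bounded observation, an inequality \eqref{spec} with $\alpha<2$ implies null controllability in every time $\tau\le1$, at cost $\exp(C\tau^{-m})$, where $m=\alpha/(2-\alpha)$. Thus any $u_0\in\cH^{1/2}$ admits a control $f$ such that $y=e^{-tA}u_0+\cS[f]$ vanishes at time $\tau$.

Drive \eqref{ns} by the same control. By \eqref{stokes} and \eqref{bil}, there is $\Gamma(\tau)=\exp(C\tau^{-m})$ such that, whenever $\Gamma\|u_0\|_{\cH^{1/2}}\le1$, the strong solution exists and
\[
\|f\|_{L^2L^2}+\|u\|_Z\le\Gamma\|u_0\|_{\cH^{1/2}},\qquad\|u(\tau)\|_{\cH^{1/2}}\le\big(\Gamma\|u_0\|_{\cH^{1/2}}\big)^2 .
\]
We iterate this quadratic estimate, as in \cite{ACU}. We may assume $T\le1$. Split $[T/2,T)$ into consecutive intervals of lengths $\tau_j=3T/(\pi j)^2$, $j\ge1$. Let $e^{-D_j}$ be the norm of the state at the start of the $j$-th interval, and put $S=\sum_j2^{-j}\log\Gamma(\tau_j)<\infty$. By Theorem \ref{thm.app}, we can arrange that $D_1\ge2+4S$.

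As long as $D_j\ge\log\Gamma(\tau_j)$, we have $D_{j+1}\ge2D_j-2\log\Gamma(\tau_j)$. By induction,
\[
2^{-j}D_j\ge\frac{D_1}2-\sum_{i<j}2^{-i}\log\Gamma(\tau_i)\ge1+S,\qquad\text{so that}\qquad\Gamma(\tau_j)e^{-D_j}\le e^{-2^j}.
\]
The construction therefore continues for all $j$. The resulting control is square integrable, $u\in Z$, and $u(T)=0$.\qed

\appendix
\section{Strong solutions in an arbitrary domain}\label{app.strong}

The following facts are classical and require nothing of $\pa\Omega$; see \cite{Soh}. The spectral theorem and the inclusion $L^\infty\cH^{1/2}\cap L^2\cH^{3/2}\subset L^4\cH^1$ give
\begin{equation}\label{stokes}
\|e^{-tA}u_0\|_Z\le C\|u_0\|_{\cH^{1/2}},\qquad\|\cS[f]\|_Z\le C\|f\|_{L^2\cH^{-1/2}},\qquad\|\cS[f]\|_Z\le C\tau^{1/4}\|f\|_{L^2L^2},
\end{equation}
uniformly for bounded $\tau$. The embeddings $H^1\subset L^6$ and $L^{3/2}\subset H^{-1/2}$ on $\R^d$ give
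\begin{equation}\label{bil}
\|u\cdot\na v\|_{L^2H^{-1/2}(\R^d)}\le C\|u\|_{L^4\cH^1}\|v\|_{L^4\cH^1}.
\end{equation}

\begin{lemma}\label{lem.stab}
The map $u\mapsto y=u+\cS[u\cdot\na u]$ is a homeomorphism from $L^4(0,\tau;\cH^1)$ onto an open subset of this space. Moreover, $u-y\in Z$ depends continuously on $y$.
\end{lemma}

\begin{proof}
For $u,u'\in L^4\cH^1$, the operator $v\mapsto v+\cS[u\cdot\na v+v\cdot\na u']$ is causal. Cut $(0,\tau)$ into finitely many intervals on which $u$ and $u'$ are small. The operator becomes block triangular, and its diagonal blocks are invertible by \eqref{stokes} and \eqref{bil}. This proves that the map is injective and that its differential is invertible. We conclude by the inverse function theorem and \eqref{bil}.
\end{proof}

Strong solutions are therefore unique, exist for a short time, and depend continuously on the data. They lie in the energy class and in $L^4_tL^6_x$. Unforced weak solutions with this property are smooth in $x$ inside $\Omega$ at almost every time, by the theorem of Serrin and Struwe \cite{Str}.

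\section{A divergence equation with small far field}\label{app.div}

Recall the Bogovskii operator of a ball $B$ \cite[Section III.3]{Gal}. It is a linear right inverse of $\dv$ on the functions of $C_c^\infty(B)$ with zero mean. It takes values in $C_c^\infty(B)^d$ and is bounded from $H^p$ to $H^{p+1}$.

\begin{lemma}\label{lem.div}
Let $h$ be smooth, supported in $\overline B_R$, with zero mean. There are $\pi,k^{out}\in C_c^\infty(B_{R_*})$ and $k^{in}\in C_c^\infty(B_1)$, linear in $h$, such that $\dv(\na\pi+k^{in}+k^{out})=h$ and
\[
\|\na\pi\|_{H^2}+\|k^{in}\|_{H^2}\lesssim\La\|h\|_{H^2},\qquad\|k^{out}\|_{H^2}\lesssim\eps^3\|h\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi=E*h$. For $|x|\ge R$ we have $\Pi=\sum_{l\ge1}\Pi_l$, where $\Pi_l$ is harmonic in $\R^d\setminus\{0\}$, homogeneous of degree $2-d-l$, and has zero spherical means. These terms are orthogonal on spheres. Choose $N$ with $(4R)^N\le\La<(4R)^{N+1}$, and let $\Pi'=\sum_{l\le N}\Pi_l$. We compare with the sphere of radius $R$ and use interior estimates. For each fixed $p$, this gives
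\begin{align*}
|\na^p\Pi'|&\lesssim(4R)^N\|h\|_{L^2}\le\La\|h\|_{L^2}&&(|x|\ge\tfrac12),\\
|\na^p(\Pi-\Pi')|&\lesssim(4R/R_*)^N\|h\|_{L^2}\lesssim\eps^3\|h\|_{L^2}&&(|x|\ge\tfrac{R_*}2).
\end{align*}
Let $\chi_1,\chi_2$ be radial cutoffs, with $\chi_1=0$ on $B_{1/2}$, $\chi_1=1$ outside $B_{3/4}$, and $\chi_2\in C_c^\infty(B_{R_*})$ equal to $1$ on $B_{R_*/2}$. For $\pi=\chi_2(\Pi-\chi_1\Pi')$ we find
\[
h-\Delta\pi=\Delta(\chi_1\Pi')-[\Delta,\chi_2](\Pi-\Pi').
\]
Both terms have zero mean, and the first is supported in $\overline B_{3/4}$. We apply the Bogovskii operator of $B_1$ to the first and that of $B_{R_*}$ to the second.
\end{proof}

\end{document}
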